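# Graph interfaces in two-phase Stefan, Hele-Shaw and evaporation problems stay smooth for all time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Lipschitz free boundary in the two-phase Stefan problem cannot create a singularity. Every singular point has been singular, and at rest, since the initial time. No flatness or non-degeneracy is assumed, and the dimension and the Lipschitz constant are arbitrary. The proof allows a drift and, for cone-monotone solutions, elliptic phases. We deduce global smooth well-posedness and exponential convergence to equilibrium for arbitrarily large monotone graph data in three problems: the two-phase Stefan problem, the two-phase Hele-Shaw problem, and the evaporation front model of Lippoth and Prokert in the regime with a comparison principle.

## 1. Introduction

Write $X=(x,y)\in\mathbb R^{n-1}\times\mathbb R$, $n\ge2$. Fix $\kappa_\pm\ge0$ and $g\in\mathbb R$. We study a function $w$ and an interface $\Gamma=\{y=h(x,t)\}$ satisfying

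$$
\begin{aligned}
&\kappa_\pm w_t=\Delta w,\quad \pm w>0 &&\text{in }\{\pm(y-h)>0\},\\
&w=0,\quad h_t=g-(1+|\nabla h|^2)(w_y^+-w_y^-)&&\text{on }\Gamma ,
\end{aligned}\tag{1.1}
$$

where $w_y^\pm$ are the one-sided derivatives. For $g=0$ this is the two-phase Stefan problem if $\kappa_\pm>0$, and the two-phase Hele-Shaw problem if $\kappa_\pm=0$. For $\kappa_-=0$, $\kappa_+=1$, $g>0$ it is the evaporation model of [LP].

Let $\kappa=\kappa_\pm$ in the two phases, $b(w)=\kappa w$ and $\chi=1_{\{w>0\}}$. The weak form of (1.1) is

$$\partial_t(b(w)+\chi)+g\,\partial_y\chi=\Delta w.\tag{1.2}$$

Let $U\subset\mathbb R^{n-1}$ be open and let $h$ be Lipschitz on $U\times[T_0,T_1]$. A *graph solution* is a continuous $W^{1,1}_{\rm loc}$ function $w$, defined on a set $\{|y-h(x,t)|<\delta_0\}$, that has the sign of $y-h$ and solves (1.2) in distributions. It is *monotone* if, for some $L$,

$$|\nabla_xw|+|w_t|\le Lw_y .\tag{1.3}$$

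If $\kappa_\pm>0$, then (1.3) holds automatically near $\Gamma$ over compact subsets of $U\times(T_0,T_1)$. Indeed, a positive caloric function vanishing on a space-time Lipschitz graph is monotone, near the graph, in a space-time cone of directions around the $y$-axis [ACS1].

### Previous results

*Stefan problem.* Classical solutions exist for short times [Me, PSS]. They exist globally near the flat equilibrium in a slab [Me] and for small temperatures [HNS]. Borodin [Bo] has published global existence theorems obtained by a difference scheme. I have not been able to compare his hypotheses with ours, and his results are not used here.

Athanasopoulos, Caffarelli and Salsa proved that Lipschitz free boundaries are $C^1$ under a non-degeneracy condition, which says that the two heat fluxes do not vanish together [ACS2]. They also treated flat free boundaries [ACS3], and Koch [Ko] proved higher regularity. Without such hypotheses, corners can persist [ACS2, §10]. Choi and Kim [CK] proved short-time regularization for initial interfaces of small slope. The recent linearization approach of [FGJ] also concerns the flat non-degenerate regime. These results leave open whether a smooth, steep interface can lose non-degeneracy and form a corner.

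*Hele-Shaw problem.* Two-phase graph solutions exist globally in the viscosity sense [CGS]. Abedin and Schwab [AS] proved $C^{1,\gamma}$ regularity assuming a $C^{1,\rm Dini}$ bound at all times. With one phase, the Baiocchi–Duvaut transform leads to an obstacle problem, and global regularity is known [AK]. That reduction is not available with two phases.

*Evaporation fronts.* Lippoth and Prokert [LP] proved short-time well-posedness.

### New results

Let $\Omega=\mathbb T^{n-1}\times(0,1)$ and $z_-<0<z_+$. Impose $w=z_-$ on $y=0$ and $w=z_+$ on $y=1$. There is exactly one flat equilibrium $w_*(y)$. It is piecewise affine, and its height $h_*$ solves $z_+/(1-h_*)+z_-/h_*=g$.

**Theorem A (global regularity).** *Let $h_0\in C^2(\mathbb T^{n-1})$ with $0<h_0<1$. Let $w_0\in C(\overline\Omega)$ satisfy the boundary conditions and vanish on $y=h_0$. On each closed side of this graph assume that $w_0$ is $C^2$, that $\partial_yw_0>0$, and that $w_0$ is harmonic if $\kappa=0$ there. Then:*

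1. *There is a unique graph solution on $\overline\Omega\times[0,\infty)$ with these data.*
2. *For $t>0$, $h$ is $C^\infty$ and $w$ is $C^\infty$ up to the boundary of each phase. Moreover, $w_y$ is bounded above and below by positive constants independent of $t$.*
3. *As $t\to\infty$, $h\to h_*$ exponentially in every $C^k$, and $w\to w_*$ exponentially in $L^\infty$.*

There is no smallness assumption and no monotonicity in time. If $h_0\in C^3$, the hypotheses on $w_0$ in an elliptic phase follow from Schauder theory and the maximum principle. Thus the Hele-Shaw problem is globally smooth for every smooth initial graph.

For the local result, call $(x_0,t_0)\in U\times(T_0,T_1)$ *regular* if, near that point, $h$ is $C^{1,\gamma}$ in $(x,t)$ for some $\gamma>0$, $\nabla w$ is Hölder continuous up to $\Gamma$ from each side, and $w_y$ has a positive lower bound. Otherwise call it *singular*.

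**Theorem B (singularities are never created).** *Let $w$ be a monotone graph solution.*

*(a) If $(x_0,t_0)$ is singular, then so is $(x_0,t)$ for every $t\in(T_0,t_0)$. Moreover, $h(x_0,t)=h(x_0,T_0)+g(t-T_0)$ on $[T_0,t_0]$, and*

$$\int_{T_0}^{t_0}\ \sup_{B_r((x_0,h(x_0,t)))}|w(\cdot,t)|\,dt=O(r^2)\qquad(r\to0).\tag{1.4}$$

*(b) If $h(\cdot,T_0)$ is $C^1$ near $x_0$, then $(x_0,t)$ is regular for all $t\in(T_0,T_1)$.*

*(c) At each time the singular set is closed in $U$ and has measure zero. It is empty if $\|\nabla h\|_\infty<(n-1)^{-1/2}$.*

*(d) If $\kappa_\pm>0$, the solution is $C^\infty$ up to $\Gamma$ near regular points.*

So persistent singularities, such as those of [ACS2], are the only obstruction to regularity of Lipschitz free boundaries in the Stefan problem.

In the model of [LP] the $y$-axis points downwards. The water pressure $\mathsf P$ is harmonic in $\{y<h\}$ and the humidity $\nu$ is caloric in $\{y>h\}$. Both equal $1$ on $\Gamma$ and $0$ on the fixed boundaries, and

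$$\mu h_t=1+(1+|\nabla h|^2)(-\alpha\mathsf P_y+\beta\nu_y).$$

**Corollary C.** *Let $\mu>0$ and $\alpha<0<\beta$. Take any $h_0\in C^3(\mathbb T^{n-1})$ with $0<h_0<1$. Take any initial humidity that satisfies the boundary conditions and is $C^2$ with $\partial_y\nu_0<0$ on the closed vapor region. Then the evaporation front exists and is smooth for all $t>0$, and it converges exponentially to the flat front. The well-posedness condition of [LP] holds uniformly in time.*

This is Theorem A with $g=1/\mu$, $w=\alpha(1-\mathsf P)/\mu$ in the water, and $w=\beta(1-\nu)/\mu$ in the vapor. The sign $\alpha<0$ means that the water pressure at the top exceeds the pressure at the front.

We do not treat $\alpha>0$, where the comparison principle is lost. We also do not treat the general velocity laws of [ACS2, AS], since we use the divergence form (1.2).

### Idea of the proof

As in [ACS2], we improve the cone of monotonicity from scale to scale. The difficulty is that the diffusion along $\Gamma$ has speed $w_y$, which may vanish.

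However, the time integral $A=\int w_y\,dt$, a derivative of the Baiocchi–Duvaut transform, is harmonic up to a bounded error. So once the *average* of $A$ over a ball is large, $A$ is positive at the center, however degenerate that point is. We use $A$ as the time cutoff in an energy inequality for the slopes. The resulting error terms carry the same degenerate weight as the dissipation and can be absorbed. The cylinders are intrinsic, in the spirit of DiBenedetto [DB].

### Conventions

In Sections 2–4 we work in the moving frame, replacing $w$ by $w(x,y+gt,t)$. With $D=\partial_t-g\partial_y$, the equation becomes

$$\partial_t\chi+Db(w)=\Delta w.\tag{1.5}$$

Put $a=w_y$ and $d=|y-h|$. Enlarge $L$ so that $L\ge1+|g|$ and $|\nabla_xw|,|Dw|\le La$. Set $\varepsilon=L\max\kappa_\pm$, so that $|Db(w)|\le\varepsilon a$ and $\kappa|g|\le\varepsilon$.

By continuity, $|\Delta w|\le\varepsilon a$ holds off $\Gamma$ in distributions at *every* time. Hence $w(\cdot,t)\in W^{2,p}_{\rm loc}$ off $\Gamma$ for all $p<\infty$.

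The rescaling $r^{-1}w(X_0+rX,t_0+rt)$ preserves $L$, $g$ and the values of $\nabla w$ and $\kappa|w|$. It replaces $\varepsilon$ by $r\varepsilon$.

In Sections 2–4, the constants $c,C,\varepsilon_0$ and those implicit in $\approx$ are *universal*: they depend only on $n$ and $L$. We write $\operatorname{avg}$ for a mean value. A *slope* is a function $v=\partial_\xi w/a$ with a constant vector $\xi\in\mathbb R^n$, $|\xi|\le2L$. On $\Gamma$ we set $v=\xi\cdot(-\nabla h,1)$. Integrals over $\Gamma$ are taken with respect to $dx$.

## 2. Estimates at a fixed time

Let $K_s=\{|x|<s,\ d<s\}$ and $K_s^+=K_s\cap\{y>h\}$. Assume that $w$ is defined in $K_{10}$ and $\varepsilon\le\varepsilon_0$. Put $X_1=(0,h(0)+1)$ and $\sigma^+=w(X_1)$. We treat the positive phase. The negative phase is symmetric, and we will also use translated and dilated versions.

Let $\omega^X$ be the harmonic measure of the Lipschitz domain $K_4^+$. We use the following classical facts [Da, Ke].

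* On $\Gamma$, $d\omega^{X_1}=\mathsf k\,dx$, where $\|\mathsf k\|_{L^q}\le C$ for a universal $q>2$, and $\int_E\mathsf k\ge c|E|^C$.
* A nonnegative harmonic function $\psi$ has nontangential limits a.e., and $\psi(X)\ge\int_\Gamma\psi\,d\omega^X$.
* (Boundary Harnack principle.) Positive harmonic functions that vanish on a piece of $\Gamma$ and agree at $X_1$ are comparable near a smaller piece.
* If a positive harmonic $\psi$ vanishes on $\Gamma\cap K_4$, then $\psi(x,h(x)+s)/s\approx\psi(X_1)\operatorname{avg}_{|x'-x|<s}\mathsf k$ for $|x|<3$ and $s<1/2$.

**Lemma 2.1.**

*(a) In $K_6^+$ we have $C_1^{-1}w/d\le a\le C_1w/d$. Hence $a$ is comparable to a constant on each Whitney ball, and $c\sigma^+d^{C_1}\le w\le C\sigma^+d^{1/C_1}$.*

*(b) Let $\tilde w$ be the harmonic replacement of $w$ in $K_6^+$, and $\tilde a=\tilde w_y$. Then $\tilde w\approx w$ and $|\nabla w-\nabla\tilde w|\le C\varepsilon a$ in $K_5^+$.*

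*(c) For a.e. $|x|<3$, as $y\downarrow h(x)$, we have $\nabla w/a\to(-\nabla h,1)$ and $\tilde a\to a^+(x)\approx\sigma^+\mathsf k(x)$. The function $N(x)=\sup_{0<y-h(x)<4}a$ satisfies $\|N\|_{L^q(|x|<3)}\le C\sigma^+$.*

*Proof.* (a) We have $\Delta w=\mathbf b\cdot\nabla w$ with $|\mathbf b|\le\varepsilon$. The Harnack inequality and the interior gradient estimate [GT] give the upper bound.

Let $X^*=(x,h(x))$ and $d=d(X)$. By cone monotonicity, $w\le w(X)$ on $B_{d/(2L)}(X^*)$. The boundary Hölder estimate gives $w(X^*+c\,d\,e_n)\le w(X)/2$ for a small universal $c$. So $a\ge w(X)/(2d)$ somewhere on the segment from this point to $X$.

In a neighborhood of the segment of width comparable to $d$ we have $|\Delta w|\le C\varepsilon w(X)/d$. There the nonnegative function $a$ differs from a harmonic function by at most $C\varepsilon w(X)$. Harnack's inequality gives $a(X)\ge cw(X)/d-C\varepsilon w(X)$, which is the lower bound. The power bounds follow by integrating $\partial_y\log w$.

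(b) We use a device from [ACS1]. Normalize $\sigma^+=1$ and let $s=1/C_1$. By (a), $w^{s-1}|\nabla w|^2\ge ca$. Hence, for a large universal $\Lambda$, the function $w+\Lambda\varepsilon w^{1+s}$ is subharmonic and $w-\Lambda\varepsilon w^{1+s}$ is superharmonic. The maximum principle gives $|w-\tilde w|\le C\varepsilon w$. Now apply the interior gradient estimate to $w-\tilde w$ on Whitney balls.

(c) Since $a\approx\tilde a\approx\tilde w/d$, the claims on $a^+$ and $N$ follow from the facts above and the maximal theorem. Suppose that $h$ is differentiable at $x$. By (a), the functions $w(X^*+s\,\cdot)/w(X^*+se_n)$ subconverge as $s\to0$, in $C^1_{\rm loc}$ of the tangent half-space. Each limit is positive, harmonic and zero on the boundary, hence linear. This gives the limit of $\nabla w/a$. ∎

In particular, a slope tends to its value on $\Gamma$ along a.e. vertical line, from both sides.

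**Lemma 2.2.** *Let $v\ge0$ in $K_4^+$ be a slope and let $\ell>0$. Let $E=\{|x|<3: v|_\Gamma\ge\ell\}$ and $E'=\{|x|<3\}\setminus E$. Then in $K_1^+$*

$$v\ge c\,\ell\,d^C|E|^C-C\varepsilon,\tag{2.1}$$

$$v\ge\ell\,\big(1-Cd-Cd^{-C}|E'|^{c}\big)-C\varepsilon.\tag{2.2}$$

*Proof.* Normalize $\sigma^+=1$. By Lemma 2.1(b), the harmonic function $\psi=\partial_\xi\tilde w+C\varepsilon\tilde a$ satisfies $v\tilde a\le\psi\le(v+2C\varepsilon)\tilde a$. Thus

$$(v(X)+2C\varepsilon)\,\tilde a(X)\ge\ell\int_Ea^+\,d\omega^X.$$

Harnack chains give $cd^C\mathsf k\le d\omega^X/dx\le Cd^{-C}\mathsf k$ and $cd^C\le\tilde a(X)\le Cd^{-C}$. Since $\int_E\mathsf k^2\ge c|E|^C$, we get (2.1).

Since $\int_{E'}\mathsf k^2\le C|E'|^{1-2/q}$ and $w\le Cd\,\tilde a$, estimate (2.2) will follow from

$$\int_{|x|<3}a^+\,d\omega^X\ge\tilde a(X)-Cw(X).\tag{2.3}$$

Let $a_s=(\tilde w(\cdot+se_n)-\tilde w)/s$. This function is positive and harmonic in $K_4^+$, and continuous on the closure. The harmonic function $a_s(X)-\int_{\Gamma\cap K_3}a_s\,d\omega^X$ is nonnegative, vanishes on $\Gamma\cap K_3$, and is at most $C$ at $X_1$. By the boundary Harnack principle it is at most $Cw$ in $K_1^+$. Let $s\to0$, using $a_s\le CN$ on $\Gamma$. This proves (2.3). ∎

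**Lemma 2.3.** *Let $\varphi\in W^{1,2}_{\rm loc}(K_3^+)$ be bounded, with vertical limits a.e. on $\Gamma$. Unmarked integrals are over $K_3^+$.*

*(a) If $\varphi\ge0$ vanishes outside $K_2$, then*

$$\int_\Gamma a^+\varphi+\frac1{\sup_{K_3}w}\int a^2\varphi\le C\int a\,(|\nabla\varphi|+\varphi).$$

*(b) We have*

$$\int_{K_1^+}a\varphi^2\le C\sigma^+\int_{\Gamma\cap K_1}\varphi^2+C\int a|\nabla\varphi|^2.$$

*(c) There is a universal $p\ge2n$ such that, if $\varphi$ vanishes outside $K_1\cap\{d\le\rho\}$, $\rho\le1$, and $V\ge0$, then*

$$\int aV\varphi^2\le C\rho\,\|V\|_{L^p}\int a|\nabla\varphi|^2.$$

*Proof.* (a) Test $\Delta w$ with $\varphi\min\{(w-\delta')_+/\delta,1\}$ and let $\delta'\to0$. This gives

$$\frac1\delta\int_{\{w<\delta\}}a^2\varphi\le C\int a\,(|\nabla\varphi|+\varphi).$$

The choice $\delta=\sup w$ bounds the second term. For the first, use $z=w$ as the variable on vertical lines. The left side becomes $\int\delta^{-1}\int_0^\delta a\varphi\,dz\,dx$. Let $\delta\to0$ and apply Fatou's lemma.

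For (b) and (c) we need a Hardy inequality. If $0\le s\le1/(2C_1)$, Lemma 2.1(a) gives $\partial_y(wd^{-s})\ge\frac12ad^{-s}$. Let $\varphi$ vanish for $d\ge2$. Multiply by $\varphi^2$ and integrate by parts on $\{d>\delta\}$. The boundary term has a favorable sign. Using $w\le C_1da$ and the Cauchy–Schwarz inequality, and letting $\delta\to0$, we obtain

$$\int a\,d^{-s}\varphi^2\le C\int a\,d^{2-s}\varphi_y^2.\tag{2.4}$$

(b) Normalize $\sigma^+=1$. Let $\mathcal E=\int a|\nabla\varphi|^2$, and let $\bar\varphi$ be the mean of $\varphi$ on $K_3^+\cap\{d>1\}$, where $a\approx1$. The Poincaré inequality on that set and (2.4) with $s=0$ give $\int a(\varphi-\bar\varphi)^2\le C\mathcal E$. Applying (a) with a cutoff yields $\int_{\Gamma\cap K_1}a^+(\varphi-\bar\varphi)^2\le C\mathcal E$.

Since $\int_{|x|<1}a^+\ge c$ and $\|a^+\|_{L^2}\le C$, we have $a^+\ge c$ on a subset of $\{|x|<1\}$ of measure at least $c$. Therefore $\bar\varphi^2\le C\int_{\Gamma\cap K_1}\varphi^2+C\mathcal E$, and (b) follows.

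(c) Take $s=1/(2C_1)$ and $p=n/s$. On a Whitney cube $Q$, the Hölder and Sobolev inequalities give

$$\int_QV\varphi^2\le C\|V\|_{L^p}\int_Qd^{-s}(\varphi^2+d^2|\nabla\varphi|^2).$$

Insert the weight $a$, which is comparable to a constant on $Q$. Sum over $Q$ and use (2.4). ∎

## 3. An entropy inequality for slopes

**Lemma 3.1.** *Two graph solutions $w,\hat w$ of (1.5) satisfy*

$$\partial_t(\chi-\hat\chi)_++D(b(w)-b(\hat w))_+\le\Delta(w-\hat w)_+ .$$

*Proof.* The function $u=w-\hat w$ is continuous, and $\Delta u$ is a measure in space-time. Mollification gives $\Delta j(u)\ge j'(u)\Delta u$ for smooth convex $j$. Hence Kato's inequality $\Delta u_+\ge1_{\{u>0\}}\Delta u$ holds.

By the chain rule, $1_{\{u>0\}}D(b(w)-b(\hat w))=D(b(w)-b(\hat w))_+$. On either interface, $u>0$ exactly where $h<\hat h$. Therefore

$$1_{\{u>0\}}\partial_t(\chi-\hat\chi)=\partial_t1_{\{h<y<\hat h\}}=\partial_t(\chi-\hat\chi)_+.\qquad∎$$

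Let $m_t=\partial_y\chi(\cdot,t)$, which is the measure $dx$ on the interface $\Gamma_t$ at time $t$. Let $\mu_t=m_t+\kappa a\,dX$. We work in a region where Lemma 2.1 applies. Integrals involving $\nabla v$ are taken off $\Gamma$.

**Lemma 3.2.** *Let $v$ be a slope and let $F$ be convex and $C^{1,1}$ on an interval containing its range. Let $\zeta\ge0$ have compact spatial support, be $C^2$ in $X$, and be Lipschitz in $t$ together with its spatial derivatives up to order two. For all $t'<t''$,*

$$\Big[\int\zeta F(v)\,d\mu_t\Big]_{t'}^{t''}+\iint\zeta aF''(v)|\nabla v|^2\le\iint F(v)\,\zeta_t\,d\mu_t\,dt+\iint aF(v)(\Delta\zeta-\kappa g\zeta_y).$$

*Proof.* By mollifying in time we may assume that $\zeta$ is $C^1$ in $t$. First omit the term containing $F''$.

Fix $k\in\mathbb R$. Apply Lemma 3.1 to $w(\cdot+s(\xi-ke_n),t)$ and $w$, and integrate against $\zeta$ over $[t',t'']$. The endpoints are allowed by continuity. Divide by $s$ and let $s\downarrow0$. At every time, the three positive parts divided by $s$ converge to

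$$(v-k)_+m_t,\qquad \kappa a(v-k)_+,\qquad a(v-k)_+,$$

with locally bounded masses. This proves the inequality for $F=(v-k)_+$. For affine $F$, difference quotients of (1.5) give equality. Integrating against $F''(k)\,dk$ gives the inequality for general $F$.

Thus the right side minus the bracket is a nonnegative linear functional $\mathcal D(\zeta)$. Inside each phase, $a$ and $av$ solve $\kappa D\psi=\Delta\psi$, so

$$(\Delta-\kappa D)(aF(v))=aF''(v)|\nabla v|^2.$$

If $0\le\eta\le1$ is smooth and compactly supported in the open phases, then $\mathcal D(\zeta)\ge\mathcal D(\eta\zeta)=\iint\eta\zeta aF''|\nabla v|^2$. Let $\eta\uparrow1$. ∎

## 4. Decay of oscillation

Put $R=5L$, $R'=61L^2$ and $M=2500L^3$. At any time when $|h(0,t)|\le1$,

$$B_2\subset K_R,\qquad K_{3R}\subset B_{R'-1},\qquad K_{10R'}\subset B_M .$$

So Section 2 applies in $B_M$ at the scales $R$ and $R'$. Moreover,

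$$\sigma(t):=\operatorname{avg}_{B_2}a(\cdot,t)\approx\sigma^++\sigma^-.$$

In Lemmas 4.1–4.3, $w$ is a monotone solution on $B_M\times I$, with $I=[t_1,t_0]$, and

$$|h(0,t)|\le1\ \text{ on }I,\qquad\int_I\sigma\,dt\le6,\qquad\varepsilon\le\varepsilon_0,\qquad\kappa|w|\le\varepsilon_0.\tag{4.1}$$

We assume no lower bound on $\sigma$ and no upper bound on $|I|$.

### Positivity persists away from the interface

**Lemma 4.1.** *Let $v$ be a slope with $0\le v\le\Theta$. Suppose that $v\ge\Theta/2$ on at least half of $\Gamma_{t_1}\cap\{|x|<1\}$. Then $v\ge c\,\Theta\,d^C-C\varepsilon$ in $B_1\times I$.*

*Proof.* Let $\zeta=(R'^2-|X|^2)_+^k$. For a large universal $k$ we have $\Delta\zeta-|\nabla\zeta|\ge-C1_{B_1}$. Also $\zeta\ge1$ on $K_{3R}$.

Following Moser's use of small powers, take $F=-\varphi^2$, where $\varphi=(v/\Theta+\delta)^{s/2}$ and $0<s,\delta<1$. Set $\mathcal I(t)=\int\zeta\varphi^2\,d\mu_t$. Lemma 3.2 gives

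$$\mathcal I(t'')-\mathcal I(t')\ge\frac{4(1-s)}s\iint\zeta a|\nabla\varphi|^2-C\iint_{B_1}a\varphi^2 .$$

Apply Lemma 2.3(b) at scale $R$ in both phases, and fix $s$ so small that the gradient term is absorbed. We get $\mathcal I(t'')-\mathcal I(t')\ge-C\int_{t'}^{t''}\sigma\mathcal I\,dt$ for all $t'<t''$. Hence $\mathcal I(t)\ge e^{-6C}\mathcal I(t_1)\ge c$.

Integrating in $y$ shows that the bulk part of $\mathcal I$ is at most $C\sup\kappa|w|\le C\varepsilon_0$. Letting $\delta\to0$, we find $\int_{\Gamma_t}\zeta\,(v/\Theta)^s\ge c$. So at each time, $v\ge c\Theta$ on a subset of $\Gamma_t\cap B_{R'}$ of measure at least $c$. Apply (2.1) at scale $R'$. ∎

### A cutoff built from the solution

Let $p$ be as in Lemma 2.3(c). Call a function $\Phi$ on $B_{3/2}\times I$ *admissible* if it is Lipschitz in $t$ with values in $L^1$ and, for a fixed universal $C$,

$$\|\Phi(\cdot,t)\|_{W^{1,2p}}\le C,\qquad\Phi\le0\ \text{ for }|X|\ge\tfrac12,\qquad\Phi_t\le a,\qquad\Delta\Phi\le m_t .$$

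Then $\Phi(\cdot,t)$ is universally bounded in $C^{1/2}$. One example is $\Phi_0=1-16L^2|X|^2$. The next lemma replaces the non-degeneracy hypothesis.

**Lemma 4.2.** *If $\int_I\sigma\,dt=6$, there is an admissible $\Phi$ with $\Phi(\cdot,t_1)\le0$ and $\Phi(0,t_0)\ge1$.*

*Proof.* Let $\mathcal P(\cdot,t)$ be the Newtonian potential with $\Delta\mathcal P=1_{B_2}Db(w)$. Lemma 2.1(a) gives $a\le C\sigma d^{-1+1/C_1}$. So the source has mass at most $C\varepsilon\sigma\rho^{\,n-1+1/C_1}$ in every ball of radius $\rho$. Summing over dyadic annuli gives $|\nabla\mathcal P|\le C_2\varepsilon\sigma$. Define

$$A(X,t)=\int_{t_1}^t\big(a-\mathcal P_y-C_2\varepsilon\sigma\big)\,ds .$$

Then $a-2C_2\varepsilon\sigma\le A_t\le a$, and $\|A(\cdot,t)\|_{L^1(B_2)}\le C$. By (1.5), in $B_2$,

$$\Delta A=\partial_y\big(\chi(t)-\chi(t_1)\big)=m_t-m_{t_1}\le m_t .$$

Let $\mathcal N$ be the $y$-derivative of the Newtonian potential of $1_{B_2}(\chi(t)-\chi(t_1))$. Then $|\mathcal N|\le2$, and $\|\nabla\mathcal N\|_{L^{2p}}\le C$ by the Calderón–Zygmund inequality. The function $A-\mathcal N$ is harmonic in $B_2$. It follows that $\|A(\cdot,t)\|_{W^{1,2p}(B_{3/2})}\le C$. By the mean value property,

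$$A(0,t_0)\ge\operatorname{avg}_{B_2}A(\cdot,t_0)-4\ge6(1-2C_2\varepsilon)-4\ge1 .$$

Take $\Phi=A-\Lambda|X|^2$ with a large universal $\Lambda$. ∎

### Positivity reaches the interface

**Lemma 4.3.** *The following holds for every sufficiently small universal $\rho_0$. Let $\Phi$ be admissible, let $v\ge0$ be a slope, and let $\ell>0$ satisfy $\ell\ge\varepsilon$. Suppose that $v\ge\ell$ on $(B_1\times I)\cap\{d\ge\rho_0\}$, and that $v(\cdot,t_1)\ge\ell$ on $\{\Phi(\cdot,t_1)>0\}$. Then $v\ge\ell/2$ on $\{\Phi>1/2\}\setminus\Gamma$.*

*Proof.* With a large universal $C_3$, define

$$\rho_j=2^{-j}\rho_0,\qquad\lambda_{j+1}=\lambda_j+C_3\rho_j^{1/4},\qquad\ell_{j+1}=\ell_j-C_3\ell\rho_j^{1/2},$$

starting from $\lambda_0=0$ and $\ell_0=\ell$. For small $\rho_0$ we have $\lambda_j\le1/2$ and $\ell_j\ge\ell/2$ for all $j$. So it suffices to prove by induction that

$$v\ge\ell_j\quad\text{on }\{\Phi>\lambda_j\}\cap\{d\ge\rho_j\}.\tag{4.2}$$

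This holds for $j=0$. Assume it for $j$, and put

$$\rho=\rho_j,\qquad u=(1-v/\ell_j)_+,\qquad\Psi=(\Phi-\lambda_j)_+,$$

$$V=1_{B_1}(1+|\nabla\Phi|^2),\qquad J_k=\iint aV\Psi^ku^2 .$$

The product $\Psi u$ vanishes where $d\ge\rho$. It also vanishes at time $t_1$, including a.e. on $\Gamma_{t_1}$.

*Step 1: an energy inequality.* Let $k\ge4$, and let the subscript $\delta$ denote spatial mollification. Use Lemma 3.2 on $[t_1,t]$ with $F=u^2$ and $\zeta=G(\Phi_\delta)$, where $G(s)=(s-\lambda_j)_+^k$. Admissibility gives

$$\zeta_t\le G'a_\delta,\qquad\Delta\zeta\le G'(m_t)_\delta+G''|\nabla\Phi_\delta|^2 .$$

We have $(m_t)_\delta\le C\delta^{-1}1_{\{d\le2L\delta\}}$. On $\Gamma_t$, cone monotonicity gives

$$a_\delta\le C\delta^{-1}\big(w(x,h+2L\delta)-w(x,h-2L\delta)\big).$$

Thus both $a_\delta|_\Gamma$ and $\int a\,(m_t)_\delta\,dy$ are bounded by $C$ times the mean of $a$ on the vertical segment $\{d\le2L\delta\}$. By Lemma 2.1(c), this mean is dominated by the maximal functions $N$ of the two phases, and its upper limit is at most $C(a^++a^-)$. Also $u\to u|_\Gamma$ along a.e. vertical line. The remaining terms converge because $a\in L^2$ and $\nabla\Phi\in L^4$, uniformly in time.

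Letting $\delta\to0$, we get

$$
\begin{aligned}
\mathcal E_k&:=\sup_t\int_{\Gamma_t}\Psi^ku^2+\iint a\Psi^k|\nabla u|^2\\
&\le C_k\int_I\!\int_{\Gamma_t}(a^++a^-)\Psi^{k-1}u^2+C_k\iint\kappa a^2\Psi^{k-1}u^2+C_kJ_{k-2}<\infty .
\end{aligned}
$$

Apply Lemma 2.3(a) with $\varphi=\Psi^{k-1}u^2$, recalling that $\kappa|w|\le1$. The first two terms on the right are at most

$$C_k\iint a\Psi^{k-1}u|\nabla u|+C_kJ_{k-2}\le\tfrac12\mathcal E_k+C_kJ_{k-2}.$$

Hence $\mathcal E_k\le C_kJ_{k-2}$.

*Step 2: the bad set is very small.* Lemma 2.3(c) with $\varphi=\Psi^{k/2}u$ gives

$$J_k\le C_k\rho\,(\mathcal E_k+J_{k-2})\le C_k\rho J_{k-2}.$$

Also $J_2\le C\int_I\|a\|_{L^2(B_1)}\|V\|_{L^2}\,dt\le C\int_I\sigma\,dt\le C$. Therefore $\mathcal E_{2i+2}\le C_i\rho^{i-1}$ for all integers $i\ge1$. By Chebyshev's inequality, at every time,

$$m_t\big(\{\Psi\ge\rho^{1/4},\ v<(1-\rho)\ell_j\}\big)\le C_i\,\rho^{(i-7)/2}.\tag{4.3}$$

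*Step 3: a pointwise bound.* Let $\Phi(X,t)>\lambda_{j+1}$ and $\rho/2\le d(X,t)\le\rho$. Put $s=\rho^{1/2}$. By the $C^{1/2}$ bound on $\Phi$, we have $\Psi\ge\rho^{1/4}$ on the part of $\Gamma_t$ over $\{|x'-x|<3s\}$, provided $C_3$ is large.

Apply (2.2) at scale $s$ around $(x,h(x,t))$, with level $(1-\rho)\ell_j$. After rescaling, $d\approx\rho^{1/2}$ and $\varepsilon$ becomes $\varepsilon\rho^{1/2}$. Using (4.3), we obtain

$$v(X,t)\ge(1-\rho)\ell_j\big(1-C\rho^{1/2}-C_i\rho^{\,ci-C}\big)-C\varepsilon\rho^{1/2}.$$

Fix a universal $i$ with $ci-C\ge1$. Since $\varepsilon\le\ell$, the right side is at least $\ell_{j+1}$ for large $C_3$. This proves (4.2) for $j+1$. ∎

### Intrinsic cylinders

Return to a monotone graph solution on $[T_0,T_1]$, in the moving frame. Fix $X_0=(x_0,h(x_0,t_0))$. Let $I_r$ be the interval of all $t\in[T_0,t_0]$ such that

$$\sup_{s\in[t,t_0]}|h(x_0,s)-h(x_0,t_0)|\le r\qquad\text{and}\qquad\int_t^{t_0}\operatorname{avg}_{B_{2r}(X_0)}a\;ds\le6r .$$

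Call the scale $r$ *active* if $T_0\notin I_r$. Let $Q_r=B_{Mr}(X_0)\times I_r$.

There is an $r_0>0$ such that, for $r\le r_0$, the solution on $Q_r$ rescales to one satisfying (4.1). It depends only on $n$, $L$, $\kappa_\pm$, $\delta_0$, the distance from $x_0$ to $\partial U$, and the local modulus of continuity of $w$.

Fix $1\le i\le n-1$, let $\phi=w_{x_i}/w_y$, and put

$$\Theta(r)=\operatorname*{osc}_{Q_r\setminus\Gamma}\phi,\qquad\Theta_0(r)=\operatorname*{ess\,osc}_{|x-x_0|<Mr}h_{x_i}(\cdot,T_0).$$

**Proposition 4.4.** *There are universal $\theta,c\in(0,1)$ and $C$ such that, for $r\le r_0$,*

$$\Theta(\theta r)\le(1-c)\Theta(r)+C\varepsilon r+4\Theta_0(r).\tag{4.4}$$

*If $r$ is active, then $\theta r$ is active and the last term can be omitted.*

*Proof.* Rescale so that $r=1$ and $X_0=0$, and write $I_1=[t_1,t_0]$. We choose $\Phi$ according to the following cases.

1. The scale is active and $\int_{I_1}\sigma=6$. Take $\Phi$ from Lemma 4.2.
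2. The scale is active and $\int_{I_1}\sigma<6$. Then $|h(0,t_1)|=1$. Take $\Phi=\Phi_0$.
3. The scale is not active, so $t_1=T_0$. Take $\Phi=\Phi_0$.

In all cases $\Phi(0,t_0)\ge1$. For $t\in I_\theta\cap I_1$, the inequality $\Phi_t\le a$ gives

$$\operatorname{avg}_{B_{2\theta}}\big(\Phi(\cdot,t_0)-\Phi(\cdot,t)\big)\le6\theta.$$

By the $C^{1/2}$ bound, $\Phi(\cdot,t)\ge1-C\theta^{1/2}>1/2$ on $B_{M\theta}$ if $\theta$ is small. In Case 1 this forces $t_1\notin I_\theta$. In Case 2, $t_1\notin I_\theta$ by definition. Thus activity passes to the scale $\theta$, and in all cases

$$Q_\theta\subset Q_1\cap\{\Phi>1/2\}.$$

Let $\Theta=\Theta(1)$. We may assume $\Theta>C\varepsilon$ with $C$ large, and in Case 3 also $\Theta\ge4\Theta_0(1)$. Otherwise there is nothing to prove.

One of the slopes $\phi-\inf_{Q_1}\phi$ and $\sup_{Q_1}\phi-\phi$ satisfies the hypothesis of Lemma 4.1. Call it $v$. Then $v\ge\ell:=c\Theta\ge\varepsilon$ on $(B_1\times I_1)\cap\{d\ge\rho_0\}$, where we may take $c\le1/16$.

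We check the initial condition of Lemma 4.3. In Case 1 it is vacuous. In Case 2, $d(\cdot,t_1)\ge1/2\ge\rho_0$ on $\{\Phi_0>0\}$. In Case 3, $v\ge\Theta/4$ a.e. on $\Gamma_{t_1}\cap B_M$. Then (2.2) gives $v(\cdot,t_1)\ge\Theta/8-C\varepsilon\ge\ell$ on $B_1\cap\{d\le\rho_0\}$, which covers the remaining points.

Lemma 4.3 now yields $v\ge c\Theta/2$ in $Q_\theta\setminus\Gamma$. ∎

## 5. Proof of Theorem B

### An active scale implies regularity

Suppose that some $r\le r_0$ is active at $(x_0,t_0)$. Inactivity is a closed condition, so $r$ is active at all nearby points. Iterating Proposition 4.4 gives $\Theta(\theta^jr)\le C\theta^{j\gamma}$ at these points, for some $\gamma>0$. By Lemma 2.1(c), $h(\cdot,t)$ is bounded in $C^{1,\gamma}$ near $x_0$, uniformly for $t$ near $t_0$.

At each time, $w$ solves $\Delta w=\mathbf b\cdot\nabla w$ in each phase, with $\mathbf b$ bounded. Boundary estimates in $C^{1,\gamma}$ domains [GT, §8.11] bound $w(\cdot,t)$ in $C^{1,\gamma}$ up to $\Gamma$. The Hopf lemma in $C^{1,\gamma}$ domains [Wi], applied to $\tilde w$, and Lemma 2.1 give a positive lower bound for $a$.

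Return to the original frame and define the hodograph transform $Y(x,z,t)$ by $Y(x,w(x,y,t),t)=y$. By (1.3), $Y$ is Lipschitz. Put $P=\nabla_{x,z}Y$. Testing (1.2) with functions $\varphi(x,w,t)$ gives

$$Y_t\,\mathfrak m=\operatorname{div}\mathbf A(P)+g\,\delta_{\{z=0\}},\tag{5.1}$$

where

$$\mathfrak m=\kappa\,dz+\delta_{\{z=0\}},\qquad\mathbf A(P',P_n)=\Big(P',-\frac{1+|P'|^2}{P_n}\Big).$$

This equation is uniformly elliptic on compact subsets of $\{P_n>0\}$, because

$$\mathbf A'(P)\xi\cdot\xi=\Big|\xi'-\frac{P'\xi_n}{P_n}\Big|^2+\frac{\xi_n^2}{P_n^2}.\tag{5.2}$$

On each side of $z=0$, $Y$ is $C^{1,\gamma}$ in space and Lipschitz in time. By interpolation, $P$ is Hölder continuous in time as well. The part of (5.1) on $z=0$ is the velocity law in (1.1), so $h_t$ is Hölder continuous. Thus $(x_0,t_0)$ is regular.

### Parts (a)–(c)

Let $(x_0,t_0)$ be singular. Then $I_r=[T_0,t_0]$ for all small $r$. So $h(x_0,\cdot)$ is constant on $[T_0,t_0]$ in the moving frame. Lemma 2.1(a) gives $\sup_{B_r}|w|\le Cr\operatorname{avg}_{B_{2r}}a$, which proves (1.4). A regular point $(x_0,t)$ with $t<t_0$ would make the left side of (1.4) at least $cr$. This proves (a).

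By (1.4) and Fatou's lemma, for a.e. $t\in(T_0,t_0)$,

$$\liminf_{r\to0}\ r^{-2}\sup_{B_r((x_0,h(x_0,t)))}|w(\cdot,t)|<\infty.\tag{5.3}$$

The harmonic polynomial $(n-1)y^2-|x|^2$ is positive in the cone $\{y>|x|/\sqrt{n-1}\}$ and vanishes on its boundary. In any strictly wider circular cone, the corresponding homogeneous harmonic function has degree less than $2$. Comparing it with $\tilde w$, we see that when (5.3) holds, the positive phase contains no truncated wider cone with vertex $(x_0,h(x_0,t))$.

This excludes singular points if $\|\nabla h\|_\infty<(n-1)^{-1/2}$. It also shows that

$$h(\cdot,t)\text{ is not differentiable at }x_0\text{ for a.e. }t\in(T_0,t_0).\tag{5.4}$$

By the theorems of Rademacher and Fubini, the singular set at time $t_0$ is null. It is closed by definition. This proves (c).

Finally, suppose that $h(\cdot,T_0)$ is $C^1$ near $x_0$. Then $\Theta_0(r)\to0$, and (4.4) gives $\Theta(\theta^jr_0)\to0$. Since $I_r=[T_0,t_0]$, it follows that $h(\cdot,t)$ is differentiable at $x_0$ for every $t\le t_0$. This contradicts (5.4) and proves (b).

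### Smoothness

Part (d) is case (i) of the next lemma.

**Lemma 5.1.** *Let $Y$ be a Lipschitz solution of (5.1) with $Y_z\ge c>0$. Suppose that $P$ is $C^\gamma$ in $\tau=(x,t)$, uniformly in $z$. Assume either*

*(i) $\kappa_\pm>0$, or*

*(ii) $Y$ is defined for $(x,z)\in\mathbb T^{n-1}\times[z_-,z_+]$ and is constant on $z=z_\pm$.*

*Then $Y$ is $C^\infty$ up to $z=0$ from each side, and up to $z=z_\pm$ in case (ii). The local estimates depend only on the assumed bounds.*

*Proof.* We may take $\gamma\le1/4$. A *cutoff* is a smooth compactly supported function $\eta(x,z,t)$ in case (i), or $\eta(t)$ in case (ii). Let $\lambda=0$ in case (i). In case (ii), let $\lambda(z)$ be affine with the boundary values of $Y$. Put $Z=\eta(Y-\lambda)$.

Write $H^s$ for $L^2_zH^s_\tau$. Let $\|\cdot\|$ and $\|\cdot\|_{\mathfrak m}$ be the $L^2$ norms for $d\tau\,dz$ and $d\tau\,d\mathfrak m$. Let $\Pi_j$ be the Littlewood–Paley blocks in $\tau$, and $Z_j=\Pi_jZ$.

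Suppose that $\nabla Z\in H^s$ for every cutoff, where $s>0$. This is true for $s<\gamma$. Then $Z$, $\eta P$ and $\eta\mathbf A(P)$ belong to $H^s$, and

$$Z_t\,\mathfrak m=\operatorname{div}(\eta\mathbf A(P))+G\,\mathfrak m,\qquad G\in L^2(\mathfrak m;H^s_\tau).\tag{5.5}$$

Here $G$ includes the term coming from $\nabla\eta\cdot\mathbf A(P)$. That term occurs only in case (i), where $dz\le C\mathfrak m$.

Apply $\Pi_j$ to (5.5) and test with $\partial_tZ_j$. Bernstein's inequality gives $\|\partial_tZ_j\|_{\mathfrak m}\le C2^{j(1/2-s)}$. The trace inequality $\|f\|_{\mathfrak m}^2\le C\|f\|\,\|f_z\|$ gives the same bound for $\nabla_xZ_j$. Hence, for every cutoff,

$$\|Z_j\|_{\mathfrak m}\le C2^{-j(s+1/2)}.\tag{5.6}$$

We use the Bony–Meyer paralinearization theorem and the standard commutator estimate [BCD, Ch. 2] in the following form. For smooth $\mathbf F$ with $\mathbf F(0)=0$,

$$\|\Pi_j\mathbf F(f)-\mathbf F'(f)\Pi_jf\|_{L^2_\tau}\le C(\|f\|_{C^\gamma})\,2^{-j(s+\gamma)}\|f\|_{H^s_\tau}.$$

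Apply this for each $z$ to $f=\tilde\eta P$, where $\tilde\eta=1$ near $\operatorname{supp}\eta$, with $\mathbf F=\mathbf A$ near the range of $P$. Commuting $\Pi_j$ with $\eta$ gains one derivative. In case (i), (5.6) controls the term $Y\nabla\eta$ in $\eta P=\nabla Z-Y\nabla\eta$. We obtain

$$\|\Pi_j(\eta\mathbf A(P))-B\nabla Z_j\|\le C2^{-j(s+\gamma)},$$

where $B=\mathbf A'(P)$ on $\operatorname{supp}\eta$ and $B$ is the identity elsewhere.

Now apply $\Pi_j$ to (5.5) and test with $Z_j$. The time derivative integrates to zero. By (5.2) and (5.6),

$$c\|\nabla Z_j\|^2\le C2^{-j(s+\gamma)}\|\nabla Z_j\|+C2^{-j(2s+1/2)}.$$

Thus $\nabla Z\in H^{s+\gamma/2}$. By induction, all $\tau$-derivatives of $Y$ and $P$ are locally in $L^2$. On each side of $z=0$ we have

$$\partial_z\mathbf A_n(P)=\kappa Y_t-\Delta_xY,\qquad Y_z=-\frac{1+|\nabla_xY|^2}{\mathbf A_n(P)}.$$

Sobolev embedding shows that all $\tau$-derivatives of $Y$ and $\mathbf A_n(P)$ are continuous up to the boundary. These two identities then give all $z$-derivatives by induction. ∎

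## 6. Proof of Theorem A

Constants in this section may depend on the data, but not on time.

**Step 1: approximation.** Let $H$ be smooth and nondecreasing, with $H=0$ on $(-\infty,-2]$, $H=1$ on $[2,\infty)$ and $H'\ge1/4$ on $[-1,1]$. Put $H_\delta(z)=H(z/\delta)$. Let $b_\delta$ be an even mollification of $b$ at scale $\delta$, and let $e_\delta=b_\delta+\delta z+H_\delta$. Consider

$$\partial_te_\delta(w^\delta)+g\,\partial_yH_\delta(w^\delta)=\Delta w^\delta\tag{6.1}$$

with the given boundary values.

Extend $w_0$ across $y=0$ and $y=1$ by odd reflection about the boundary values. Let $w_0^\delta$ be its radial mollification at scale $\delta/(2\operatorname{Lip}w_0)$. For small $\delta$ these data satisfy all compatibility conditions. So the uniformly parabolic problem (6.1) has a global smooth solution with values in $[z_-,z_+]$ [LSU].

We have $\partial_yw_0^\delta\ge c$ and $|\nabla w_0^\delta|\le C$. We also have $|\Delta w_0^\delta|\le Ce_\delta'(w_0^\delta)$, for the following reasons.

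* If the mollification ball meets the interface, then $|w_0^\delta|\le\delta$. So $e'_\delta\ge1/(4\delta)$, while $|\Delta w_0^\delta|\le C/\delta$.
* Elsewhere in an elliptic phase, $\Delta w_0^\delta=0$.
* Elsewhere in a parabolic phase, $|\Delta w_0^\delta|\le C$ and $e_\delta'\ge\kappa_\pm/2$.

Thus (1.3) holds at $t=0$ with $L$ independent of $\delta$. It also holds on $y=0,1$, where $\nabla_xw^\delta=0$, $w^\delta_t=0$ and $w_y^\delta\ge0$. Each space-time directional derivative of $w^\delta$ solves the linearization of (6.1). By the maximum principle, (1.3) holds everywhere.

Consequently $|\Delta w^\delta|\le C\partial_ye_\delta(w^\delta)$. Integrating in $y$ gives $\int_{B_\rho\cap\Omega}|\Delta w^\delta|\le C\rho^{n-1}$. By odd reflection and Morrey's estimate, $w^\delta(\cdot,t)$ is uniformly bounded in $C^{1/2}$. By (1.3), the same bound holds in time.

Along a subsequence, $w^\delta\to w$ locally uniformly and $H_\delta(w^\delta)\rightharpoonup\chi$, with $1_{\{w>0\}}\le\chi\le1_{\{w\ge0\}}$. The limit satisfies (1.2) and (1.3) in distributions. Hence $\{w=0\}=\{h_-\le y\le h_+\}$, where $h_\pm$ are Lipschitz and equal $h_0$ at $t=0$. By the Hölder bound, they stay in a fixed compact subinterval of $(0,1)$.

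**Step 2: the zero set is a graph.** Use the moving frame. Over the open set $O=\{(x,t):h_-<h_+\}$, consider the region $\{y>h_-\}$. There $w\ge0$, and $w$ solves $\kappa_+Dw=\Delta w$ where it is positive. So $w$ is a subsolution, and $\partial_t\chi=\Delta w-\kappa_+Dw\ge0$.

Suppose that $h_+$ is not locally nonincreasing in $t$ on $O$. Then this region contains a segment $\{(x,y)\}\times[t',t'']$ with $h_+(x,t')<y<h_+(x,t'')$. Near its initial end $\chi=1$, so $\chi=1$ in a tube around it. In that tube $\kappa_+Dw=\Delta w$, and $w$ is analytic in $X$. This is impossible at a point of $\{y=h_+\}$, where $w$ vanishes on one side and is positive on the other.

Symmetrically, $h_-$ is locally nondecreasing on $O$. Therefore $h_+=h_-=:h$.

The function $w$ is continuous and monotone on vertical lines, and smooth in $X$ off $\Gamma$. So $w_y\in L^1_{\rm loc}$, and (1.3) gives $w\in W^{1,1}_{\rm loc}$. Thus $w$ is a monotone graph solution.

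**Step 3: uniqueness.** Let $\hat w$ be another graph solution with the same data, and fix a finite time interval. Write Lemma 3.1 in the original frame. Test it with a smooth concave $\zeta(y)$ that vanishes at $0$ and $1$ and equals $1$ near both interfaces. This is justified by first using mollifications of $(\zeta-\delta)_+$, since $w-\hat w$ vanishes continuously on $y=0,1$.

We get $\chi\le\hat\chi$ and $b(w)\le b(\hat w)$, and by symmetry equality. So the interfaces agree and $w=\hat w$ in parabolic phases. In elliptic phases, $w=\hat w$ by the maximum principle.

**Step 4: uniform regularity.** Apply Proposition 4.4 with $T_0=0$. The radius $r_0$ does not depend on $(x_0,t_0)$, and $\Theta_0(r)\le Cr$. Iterating (4.4) gives

$$\sup_{t\ge0}\|h(\cdot,t)\|_{C^{1,\gamma}}<\infty .$$

As in Section 5, $w(\cdot,t)$ is then uniformly bounded in $C^{1,\gamma}$ on each closed phase. The Harnack inequality and the Hopf lemma, applied at each fixed time, give $w_y\ge c$ on both sides of $\Gamma$ and on $y=0,1$. Since $w_y$ is caloric or harmonic in each phase and $\partial_yw_0\ge c$, the minimum principle gives $w_y\ge c$ everywhere.

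So $Y$ is defined on $\mathbb T^{n-1}\times[z_-,z_+]\times[0,\infty)$ and satisfies the hypotheses of Lemma 5.1(ii) uniformly in time. It is smooth on each side of $z=0$ for $t>0$, and all its derivatives are bounded for $t\ge1$.

**Step 5: convergence.** Let $Y_*$ be the hodograph transform of $w_*$. Both $\nabla Y$ and $\nabla Y_*$ lie in a fixed compact convex subset of $\{P_n>0\}$. Subtract the two equations (5.1) and test with $Y-Y_*$, which vanishes on $z=z_\pm$. By (5.2) and the Poincaré and trace inequalities,

$$\frac d{dt}\int|Y-Y_*|^2\,dx\,d\mathfrak m\le-c\int|\nabla(Y-Y_*)|^2\,dx\,dz\le-c'\int|Y-Y_*|^2\,dx\,d\mathfrak m .$$

Hence $\int|Y-Y_*|^2\,dx\,d\mathfrak m$ and $\int_t^{t+1}\|\nabla(Y-Y_*)\|_{L^2}^2\,ds$ decay exponentially. Interpolating with the bounds of Step 4 gives exponential decay of $Y-Y_*$ in every $C^k$ on each side of $z=0$. Since $h=Y|_{z=0}$ and $w$ is the inverse of $Y$ in the vertical variable, Theorem A follows. ∎

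## References

[AS] F. Abedin, R. W. Schwab, *Regularity for a special case of two-phase Hele-Shaw flow via parabolic integro-differential equations*, arXiv:2008.01272.

[AK] T. Alazard, H. Koch, *The Hele-Shaw semi-flow*, arXiv:2312.13678.

[ACS1] I. Athanasopoulos, L. Caffarelli, S. Salsa, *Caloric functions in Lipschitz domains and the regularity of solutions to phase transition problems*, Ann. of Math. 143 (1996), 413–434.

[ACS2] I. Athanasopoulos, L. Caffarelli, S. Salsa, *Regularity of the free boundary in parabolic phase-transition problems*, Acta Math. 176 (1996), 245–282.

[ACS3] I. Athanasopoulos, L. Caffarelli, S. Salsa, *Phase transition problems of parabolic type: flat free boundaries are smooth*, Comm. Pure Appl. Math. 51 (1998), 77–112.

[BCD] H. Bahouri, J.-Y. Chemin, R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer, 2011.

[Bo] M. A. Borodin, *Existence of the global classical solution for a two-phase Stefan problem*, SIAM J. Math. Anal. 30 (1999), 1264–1281.

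[CGS] H. Chang-Lara, N. Guillen, R. W. Schwab, *Some free boundary problems recast as nonlocal parabolic equations*, Nonlinear Anal. 189 (2019).

[CK] S. Choi, I. Kim, *The two-phase Stefan problem: regularization near Lipschitz initial data by phase dynamics*, Anal. PDE 5 (2012), 1063–1103.

[Da] B. Dahlberg, *Estimates of harmonic measure*, Arch. Rational Mech. Anal. 65 (1977), 275–288.

[DB] E. DiBenedetto, *Degenerate Parabolic Equations*, Springer, 1993.

[FGJ] F. Ferrari, D. Giovagnoli, D. Jesus, *A transmission problem arising from the two-phase Stefan problem*, arXiv:2608.24734.

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[HNS] M. Hadžić, G. Navarro, S. Shkoller, *Local well-posedness and global stability of the two-phase Stefan problem*, SIAM J. Math. Anal. 49 (2017), 4942–5006.

[Ke] C. Kenig, *Harmonic Analysis Techniques for Second Order Elliptic Boundary Value Problems*, CBMS 83, AMS, 1994.

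[Ko] H. Koch, *Classical solutions to phase transition problems are smooth*, Comm. Partial Differential Equations 23 (1998), 389–437.

[LSU] O. Ladyzhenskaya, V. Solonnikov, N. Ural'tseva, *Linear and Quasi-linear Equations of Parabolic Type*, AMS, 1968.

[LP] F. Lippoth, G. Prokert, *Well-posedness for a moving boundary model of an evaporation front in a porous medium*, arXiv:1702.04530.

[Me] A. M. Meirmanov, *The Stefan Problem*, de Gruyter, 1992.

[PSS] J. Prüss, J. Saal, G. Simonett, *Existence of analytic solutions for the classical Stefan problem*, Math. Ann. 338 (2007), 703–755.

[Wi] K.-O. Widman, *Inequalities for the Green function and boundary continuity of the gradient of solutions of elliptic differential equations*, Math. Scand. 21 (1967), 17–37.
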